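\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\pone}{\mathbb P^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\ghat}{\widehat{\mathfrak g}}
\newcommand{\z}{\mathfrak z}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\LG}{G^\vee}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\lr}{\langle\lambda,\rho\rangle}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
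\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Boundary conditions for the universal oper equation]{The universal oper equation for Hecke operators and its boundary conditions at real ovals and parabolic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof, Frenkel and Kazhdan proved that the first Hecke operator for $PGL_n$-bundles on a complex curve satisfies the universal oper equation. We extend this equation to a boundary value problem, for any semisimple group over $\R$ or $\C$ and any level structure. The Hecke operators at non-real points are generalized minors of a solution with values in the dual group. For every real form, we show that the boundary value of this solution on the real locus lies in the closure of an explicit twisted conjugacy class, determined by the half-sum of the positive roots of a maximal compact subgroup. This yields reality conditions on spectral opers for all real forms. We also determine the boundary value at a complex parabolic point and use it to compute the Iwahori--Hecke algebra at the critical level.
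\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan relates Hecke operators on half-densities on $\Bun_G$ to opers for the dual group $\LG$. The link is a differential equation. Theorem 1.18 of \cite{EFK2} says that, over $\C$ and for $G=PGL_n$, the operator $H_{\omega_1}(x)$ satisfies an equation of order $n$ in $x$ whose coefficients are the quantum Hitchin Hamiltonians. Equations for all $G$ and all coweights are predicted in \cite{EFK2}, Conjecture 5.5.

On a curve with real points or parabolic points, these equations have to be supplemented by boundary conditions. Over $\R$ the boundary conditions constrain the opers which can occur in the spectrum. The problem of finding them is discussed in \cite{GW}, Sect.~6 and \cite{EFK4}, Sect.~4. The latter paper treats $GL_1$ and proposes conditions for the two real forms of type $A_1$. The behavior at parabolic points was found in \cite{EFK3} for $PGL_2$ on $\pone$. More recently, compactness of the Hecke operators for $PGL_2$ was proved in \cite{Po}, and discreteness of real $SL_n$-opers in \cite{DW}.

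In this paper we find the boundary conditions along the real locus for every real semisimple group (Theorem \ref{real}), and at complex parabolic points for every semisimple group (Theorem \ref{parab}). In both cases we show that there are no further local relations.

\subsection{Main objects}

Let $X$ be a smooth connected projective curve over $\R$. We write $x\mapsto\bar x$ for the conjugation on $X(\C)$ and call the components of $X(\R)$ {\em ovals}. A complex curve is regarded as a real curve for which $X(\C)$ has two components.

Let $G$ be a connected semisimple group over $\R$, let $\theta$ be a Cartan involution, and let $K=G^\theta$. We denote by $\Bun$ the stack of $G$-bundles on $X$ trivialized along an effective divisor $D$. This divisor may be empty or non-reduced, and at any of its points the trivialization may be replaced by a parabolic structure.

Fix a pinning of the complex dual group $\LG$, with maximal unipotent subgroup $N^\vee$. Let $\theta^\vee$ be the pinned automorphism of $\LG$ dual to the outer class of $\theta$. The half-sum $\rho$ of the positive roots of $G$ belongs to a principal $\mathfrak{sl}_2$-triple $(p_{-1},2\rho,p_1)$ in $\g^\vee$. Let $p_1,\ldots,p_r$ be a homogeneous basis of the centralizer of $p_1$. In a local coordinate, an oper has the canonical form
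\begin{equation}\label{oper}
\pa_x+a(x),\qquad a(x)=p_{-1}+\sum_jv_j(x)p_j.
\end{equation}
By \cite{FF,BD}, the Hitchin Hamiltonians on $\Bun$ are the coefficients $v_j(x)$ of an operator-valued oper on $X(\C)\setminus D$, the {\em universal oper}.

For a dominant coweight $\la$ of $G_\C$, let $V_\la$ be the irreducible $\LG$-module with highest weight vector $v_\la$. Let $v'_\la$ be a highest weight vector of $V_\la^*$. Define the generalized minor $\Delta_\la(g)=\langle v'_\la,g^{-1}v_\la\rangle$, normalized by
\begin{equation}\label{minor}
\Delta_\la(e^{-itp_{-1}})=t^{2\lr}.
\end{equation}

\subsection{Hecke operators}

The Hecke operator $H_\la(x)$ of \cite{EFK2,EFK4} integrates a half-density over the modifications of type $\la$ at $x$. We fix its normalization, a positive constant independent of $X$ and $D$, in the course of the proofs. Operator identities below hold on smooth half-densities, at any bundle whose relevant modifications lie in the domain of the half-density.

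We first state the equations themselves. An {\em operator-valued point} of an affine variety means a homomorphism from its ring of functions to operators. All the operators in the next two theorems commute with one another.

\begin{theorem}\label{eq}
For non-real $x\notin D$ there is an operator-valued point $A(x)$ of $\LG$ such that $H_\la(x)=\Delta_\la(A(x))$ for all $\la$, and
\begin{equation}\label{system}
\pa_xA=-a(x)A,\qquad \pa_{\bar x}A=A\,\theta^\vee(a(\bar x)),\qquad
A(\bar x)=e^{2\pi i\rho}\,\theta^\vee(A(x))^{-1}.
\end{equation}
\end{theorem}

Here we use conjugate coordinates at $x$ and $\bar x$. A change of coordinate acts on $A$ by the gauge transformations which preserve the form \eqref{oper}. These involve square roots of derivatives, which we take to be conjugate at $x$ and $\bar x$. Along an oval we use real coordinates of a fixed orientation and positive square roots.

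It follows that $H_\la$ satisfies every differential equation satisfied by the canonical section $v_\la$ of the universal oper bundle. These are the equations predicted in \cite{EFK2}, Conjecture 5.5. For $PGL_n$ and $\la=\omega_1$ we recover \cite{EFK2}, Theorem 1.18. A $\LG$-valued holonomy underlying the Hecke operators was suggested by gauge theory in \cite{GW}.

\subsection{The case $F=\R$}

For $P\in\Bun(\R)$ and real $x\notin D$, the automorphism group of the fiber $P_x$ is an inner form of $G$. It is locally constant in $x$ and $P$. Since the next theorem is local, we call this form $G$ again. Let $\Lambda_G$ be the set of dominant coweights which are conjugate to cocharacters defined over $\R$. These label the Hecke operators at $x$.

Let $\rho_K$ be the half-sum of the positive roots of $K$. We view it as a $\theta$-invariant weight of a fundamental Cartan subalgebra, and hence as a semisimple element of $\g^\vee$. Let $a_K$ be the unique element of the Kostant slice $p_{-1}+\sum_j\C p_j$ whose semisimple part is conjugate to $\rho_K$. Set
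\begin{equation}\label{class}
A_G=e^{2\pi ia_K}e^{2\pi i\rho},\qquad
\OO_G=\{gA_G\,\theta^\vee(g)^{-1}\mid g\in\LG\}.
\end{equation}
Let $b:Y_G\to\ol{\OO}_G$ be the normalization of $\ol\OO_G$ in the field generated over $\C(\OO_G)$ by the square roots $\Delta_\la^{1/2}$, $\la\in\Lambda_G$.

We denote by $\z$ the algebra of functions on opers on the formal disc. We denote by $\HH(G)$ the convolution algebra of all invariant distributions on the real affine Grassmannian at the critical level (Section \ref{dist}). The following is our main result.

\begin{theorem}\label{real}\hfill
\begin{enumerate}
\item The action of $\LG$ lifts to $Y_G$, and $\C[Y_G]=\bigoplus_{\la\in\Lambda_G}V_\la$, with highest weight vectors $\Delta_\la^{1/2}$.
\item For real $x\notin D$ there is an operator-valued point $y(x)$ of $Y_G$ such that
\begin{equation}\label{realeq}
\pa_xy=-a(x)\cdot y,\qquad H_\la(x)=\Delta_\la^{1/2}(y(x)),\quad\la\in\Lambda_G.
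\end{equation}
\item The solution of Theorem \ref{eq} has a boundary value, and
\begin{equation}\label{bc}
\lim_{t\downarrow0}A(x+it)=b(y(x)).
\end{equation}
\item The jets of $a$ and the point $y$ define an isomorphism $\z\otimes\C[Y_G]\simeq\HH(G)$. A function on $\LG$ vanishes on the boundary value for all $X$ and $D$ if and only if it vanishes on $\OO_G$.
\end{enumerate}
\end{theorem}

\begin{remark}
Formula \eqref{class} gives the following examples.

(i) For compact $G$ we have $\OO_G=\{1\}$.

(ii) For split $PGL_2$, the element $-A_G$ is regular unipotent and $Y_G=\C^2$. For split $PGL_3$ we have $Y_G=SL_3/SL_2$.

(iii) Let $G=PU(p,q)$. If $p+q$ is odd, $A_G$ is an involution with eigenspaces of dimensions $p$ and $q$. If $p+q$ is even, $(-1)^pA_G$ is unipotent, with $\min(p,q)$ Jordan blocks of size $2$ and no larger ones.

(iv) For split $E_8$, the class $\OO_G$ is the unipotent class $4A_1$. Part (1) then agrees with the theorem of \cite{AHV} on the model orbit.

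By part (1), the class $\OO_G$ is always spherical. Such classes have been studied in \cite{Ca,Lu}.\qed
\end{remark}

\subsection{Parabolic points}

Consider a non-real point $z=0$ at which the bundles carry a Borel reduction. In the coordinate $u=\log z$, the coefficients $v_j$ of the universal oper are holomorphic in $z$ and vanish at $z=0$ (see \cite{EFK1}, Sect.~6 and \cite{Fr1}, Ch.~9). Let $\z_I$ be the polynomial algebra on their remaining Taylor coefficients.

Let $\HH_I$ be the convolution algebra of all Iwahori-invariant distributions on the complex affine flag variety, with the twist corresponding to half-densities (Section \ref{iwahori}). It acts by modifications {\em at} the parabolic point. Put
\[
\ZZ=\{g\in\LG\mid\Ad_g(p_{-1})=-p_{-1}\}.
\]

\begin{theorem}\label{parab}
Write $A(u)$ for $A$ in the coordinate $u$. As $\re u\to-\infty$ with $\im u$ bounded, the limit
\[
A_0=\lim e^{up_{-1}}A(u)e^{-\bar up_{-1}}
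\]
exists and is an $\HH_I$-valued point of $\ZZ$. Together with the holomorphic and anti-holomorphic Hamiltonians, it defines an isomorphism
\begin{equation}\label{iwiso}
\z_I\otimes\z_I\otimes\C[\ZZ]\overset{\sim}{\longrightarrow}\HH_I.
\end{equation}
In particular, $\HH_I$ is commutative. In the coordinate $z$ we have, as $x\to0$,
\begin{equation}\label{asym}
H_\la(x)=|x|^{2\lr}\Bigl(\Delta_\la\bigl(e^{-\log|x|^2\,p_{-1}}A_0\bigr)+o(1)\Bigr).
\end{equation}
\end{theorem}

\subsection{Reality conditions}

Prescribe a real form $G_C$ on each oval $C$, and consider the corresponding part of $\Bun(\R)$. Our operators act by transposition on distributional half-densities on this stack (Section \ref{eigen}).

\begin{corollary}\label{reality}
Let $\psi$ be a non-zero distribution which is a joint eigenvector either of the Hitchin Hamiltonians or of the operators $H_\la(x)$ with $x$ non-real.

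Then $\psi$ is an eigenvector of the Hamiltonians. For its oper, the system \eqref{system} has a single-valued $\LG$-valued solution $A$ on $X(\C)\setminus(X(\R)\cup D)$, whose boundary value on each $C\setminus D$ lifts to a flat section $y$ with values in $Y_{G_C}$. Whenever a Hecke operator acts on $\psi$ by a scalar, this scalar is $\Delta_\la(A(x))$ or $\Delta^{1/2}_\la(y(x))$.

If $\Bun$ is generically a finite gerbe over a variety and the integral operators $H_\la(x)$ are bounded on $L^2$, the same conclusions hold for each of their joint eigenvectors in $L^2$.
\end{corollary}

\begin{remark}
These conditions are necessary. We do not prove that every oper satisfying them occurs in the spectrum, nor that the Hecke operators are bounded or compact. We also do not determine boundary values at real marked points or at points of higher level.\qed
\end{remark}

\subsection{The structure of the paper}

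In Section \ref{dist} we describe $\HH(G)$ as a module, using the theorem of Beilinson and Drinfeld on which \cite{EFK2} also relies. In Section \ref{ops} we show that Hecke operators have limits when a point collides with its conjugate. In Section \ref{compact} we apply this to the compact form and obtain Theorem \ref{eq}. Theorem \ref{real} is proved in Section \ref{general}, by solving the boundary value problem on a strip with the form $G$ on one side and the compact form on the other. Sections \ref{iwahori} and \ref{eigen} contain the proofs of Theorem \ref{parab} and Corollary \ref{reality}.

\section{Generalities on $D$-modules and distributions}\label{dist}

\subsection{The Hecke algebra}

Let $S$ be a closed subscheme of a smooth real variety $W$. A distribution on $S$ is a distribution on $W(\R)$ annihilated by the ideal of $S$. Dually, a smooth function on $S$ is a smooth function on $W(\R)$ modulo the closed ideal generated by the ideal of $S$. These notions do not depend on $W$. A distribution on an ind-scheme is a distribution on a closed subscheme of finite type. Distributions form a sheaf of right $D$-modules $\mathcal Db$. Complex schemes are treated by restriction of scalars.

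For lattices $\Lambda,\Lambda'$ in $\g(\!(z)\!)$, put
\[
\det(\Lambda':\Lambda)=\det(\Lambda'/\Lambda\cap\Lambda')\otimes\det(\Lambda/\Lambda\cap\Lambda')^{-1}.
\]
Let $\KK$ be the line bundle on $\Gr=G(\!(z)\!)/G[[z]]$ with fibers $\KK_g=\det(\Ad_g\g[[z]]:\g[[z]])$. We define $\HH(G)$ as the space of $G(\R[[z]])$-invariant distributions which pair with smooth sections of $|\KK|^{1/2}$. Since $\KK_{gg'}=\KK_g\otimes\KK_{g'}$, it is an algebra under convolution. Its non-archimedean analogue was introduced in \cite{BK}.

The orbit $\Gr_\la$ has real points exactly when $\la\in\Lambda_G$, and these points form one $G(\R[[z]])$-orbit. The tangent space of $\Gr_\la$ is $\Lambda/\Lambda\cap\Lambda'$. It is dual to $\Lambda'/\Lambda\cap\Lambda'$ under the residue pairing defined by the Killing form and $dz$. Hence $\KK|_{\Gr_\la}=K_{\Gr_\la}^2$, and sections of $|\KK|^{1/2}$ restrict to densities on $\Gr_\la(\R)$.

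Integration of these densities defines a positive element $h_\la\in\HH(G)$. As in \cite{BK,EFK2}, the integral converges because $\ol{\Gr}_\la$ has rational singularities and its boundary has codimension at least two.

\subsection{The theorem of Beilinson and Drinfeld}

Over $\C$, the bundle $\KK$ has a square root $L$. It is equivariant for $G_{\rm ad}[[z]]$, for $\Der\C[[z]]$, and for the affine algebra $\ghat$ at the critical level. The bundle $K_{\Gr_\la}\otimes L^{-1}$ has an invariant section $\omega_\la$, of degree $-\lr$ for loop rotation (\cite{BD}, Sect.~4.6 and formula (241)).

We have $\z=\C[\pa^kv_j]$. For a $\LG$-module $V$, the Lie algebra $\Der\C[[z]]$ acts on the space $\z\otimes V$ of sections of the universal oper bundle. The generator of translations acts by
\begin{equation}\label{der}
\pa(c\otimes v)=\pa c\otimes v+c\otimes p_{-1}v+\sum_jcv_j\otimes p_jv.
\end{equation}
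The lowest degree in $\z\otimes V_\la$ is $-\lr$, and it is attained only on $\C v_\la$.

\begin{theorem}[\cite{FF}; \cite{BD}, Sects.~3.2, 5.4, 5.5; see also \cite{Ra}]\label{BD}
The algebra of $\g[[z]]$-invariants in the vacuum module $\mathbb V$ is isomorphic to $\z$, functorially in $\g$, and its elements come from the center of the completed enveloping algebra. For the irreducible right $D$-module $\IC_\la$ supported on $\ol\Gr_\la$, we have
\[
\Gamma(\Gr_\C,\IC_\la\otimes L^{-1})^{\g[[z]]}\simeq\z\otimes V_\la,
\]
compatibly with the actions of $\z$ and $\Der\C[[z]]$.
\end{theorem}

\begin{lemma}\label{tann}
Every $\z$-linear map $\z\otimes V\to\z\otimes V'$ commuting with $\pa$ is induced by a $\LG$-map $V\to V'$.
\end{lemma}

\begin{proof}
It suffices to show that an element $s\in\z\otimes V$ with $\pa s=0$ lies in $V^{\LG}$. Suppose that $s$ depends on $\pa^kv_j$, with $k$ maximal. Then $\pa s$ depends on $\pa^{k+1}v_j$, which is impossible. So $s\in V$, and \eqref{der} shows that $s$ is killed by $p_{-1},p_1,\ldots,p_r$. These elements generate $\g^\vee$.
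\end{proof}

\subsection{From sections to distributions}

Let $Z=\Gr_\la$ with $\la\in\Lambda_G$, and let $\pa Z=\ol Z\setminus Z$. We first work away from $\pa Z$. Let $\delta_Z$ be the $D$-module direct image of $K_Z$. Choose a local smooth ambient variety $W$, with real coordinates $(s,t)$ in which $Z=\{t=0\}$. The formula
\[
\sum_mc_m(s)\,ds\cdot\pa_t^m\longmapsto\sum_mc_m(s)\,|ds|\,\delta(t)\cdot\pa_t^m
\]
defines an injective $D$-linear map, canonical up to sign. On real points, $L$ and $|\KK|^{1/2}$ differ by a flat line bundle. We therefore obtain a map of twisted $D$-modules
\[
\iota:\delta_Z\otimes L^{-1}\longrightarrow\mathcal Db\otimes|\KK|^{-1/2},
\]
which is globally defined once we normalize it by $\iota(\omega_\la)=h_\la$.

\begin{lemma}\label{orbit}
Away from $\pa Z$, every invariant distribution supported on $Z$ is the image under $\iota$ of an invariant algebraic section.
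\end{lemma}

\begin{proof}
Write the distribution locally as $\xi=\sum_{|m|\le k}\xi_m(s)\delta(t)\pa_t^m$. The Lie algebra acts transitively on $Z$. Hence $\xi$ is killed by operators $\pa_{s_i}+\sum_lc_{il}\pa_{t_l}+c_i$ with holomorphic coefficients and $c_{il}(s,0)=0$. These equations express each $\pa\xi_m/\pa s_i$ as a linear combination of the $\xi_{m'}$ with holomorphic coefficients. So the $\xi_m$ are analytic.

Thus $\xi$ is locally the image of a holomorphic section, which is killed by the Lie algebra because $\iota$ is injective. Such germs of order at most $k$ form a local system on the simply connected homogeneous space $Z(\C)$. The germ therefore extends to a global invariant section, which is algebraic by homogeneity. Its image equals $\xi$ everywhere, since the real group is transitive on $Z(\R)$.
\end{proof}

\begin{proposition}\label{linear}
There is an isomorphism
\[
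\bigoplus_{\la\in\Lambda_G}\z\otimes V_\la\simeq\HH(G)
\]
compatible with $\z$ and $\Der\C[[z]]$ and sending $v_\la$ to a multiple of $h_\la$. The group $G_{\rm ad}(\R[[z]])$ acts trivially on $\HH(G)$.
\end{proposition}

\begin{proof}
We use two known facts. First, for a regular holonomic $D$-module the complexes of distribution solutions and of hyperfunction solutions coincide (\cite{Ka}, Sect.~8). For $\IC_\la$ this complex is, locally on $W(\R)$, the $!$-restriction to $W(\R)$ of the intersection complex of $\ol Z$. Second, by parity vanishing \cite{Lus}, the $!$-restriction of the intersection complex to a smaller orbit $Z'$ lies in degrees $\ge2-\dim Z'$.

The latter restriction has locally constant cohomology, and $Z'(\R)$ has real codimension $\dim Z'$ in $Z'(\C)$. So the $!$-restriction of the solution complex to $Z'(\R)$ lies in degrees $\ge2$. It follows that every $D$-linear map $\IC_\la\to\mathcal Db$ extends uniquely across $\pa Z(\R)$. The second fact also shows that the local cohomology of $\IC_\la$ along $\pa Z$ vanishes in degrees $0$ and $1$. Hence algebraic sections of $\IC_\la$ extend uniquely across $\pa Z$ as well.

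Thus $\iota$ extends to $\IC_\la\otimes L^{-1}$. By uniqueness, the extension is independent of $W$ and commutes with $G_{\rm ad}(\R[[z]])$, $\ghat$ and $\Der\C[[z]]$. Theorem \ref{BD} now gives a map $\z\otimes V_\la\to\HH(G)$ whose image is fixed by $G_{\rm ad}(\R[[z]])$.

This map remains injective after restriction away from $\pa Z$, so the sum of these maps is injective. To see that it is surjective, apply Lemma \ref{orbit} to a maximal orbit in the support of a given element, subtract, and continue by induction.

Finally, $h_\la-\iota(\omega_\la)$ has degree $-\lr$ and is supported on $\pa Z$. So it lies in $\bigoplus_{\nu<\la}\z\otimes V_\nu$, where all degrees are larger. Hence it is zero.
\end{proof}

We shall apply this also to $G_1=\operatorname{Res}_{\C/\R}G_\C$. The real structure of $G$ identifies $(G_1)_\C$ with $G_\C\times G_\C$. Thus $\HH(G_1)$ is a module over $\z\otimes\z$ with two commuting derivations $\pa_1,\pa_2$. We label $\Lambda_{G_1}$ by its first components, which are all the dominant coweights of $G_\C$.

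\section{Hecke operators and their limits}\label{ops}

\subsection{The action on half-densities}

We need slightly more general stacks than those of the Introduction. Let $\GG$ be a smooth affine group scheme over $X$ with connected semisimple generic fiber, and let $\Bun$ be the stack of $\GG$-torsors. The fiber of $K_{\Bun}$ at $P$ is $\det R\Gamma(X,\ad P)$. A smooth half-density is a compatible choice of smooth sections of $|K_{\Bun}|^{1/2}$ for all real families of torsors.

Let $x$ be a real point at which $\GG$ is semisimple, with an analytic local coordinate. Identify $\operatorname{Aut}P$ with $G$ near $x$, within a fixed outer class. A point $g\in\Gr$ defines a modification $P_g$, and $K_{\Bun,P_g}=K_{\Bun,P}\otimes\KK_g$. For $\xi\in\HH(G)$ put
\[
(\xi(x)f)(P)=\langle\xi,\ g\mapsto f(P_g)\rangle.
\]
By Proposition \ref{linear}, this does not depend on the identification. At a non-real point the same formula gives an action of $\HH(G_1)$, with the two factors of $(G_1)_\C$ corresponding to $x$ and $\bar x$. By definition, $H_\la(x)=h_\la(x)$. We record three properties.

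\smallskip
(H1) The map $\xi\mapsto\xi(x)$ is multiplicative, and operators at different closed points commute. The half-density $\xi(x)f$ is smooth in $x$ and $P$, and $\pa_x\,\xi(x)=(\pa\xi)(x)$. Indeed, moving $x$ infinitesimally amounts to translating the gluing function $g$. At non-real points, $\pa_x$ and $\pa_{\bar x}$ correspond to $\pa_1$ and $\pa_2$.

\smallskip
(H2) The elements of $\z$ are supported at the base point. They act by the Hitchin Hamiltonians, by the definition of the latter \cite{BD}. These differential operators are holomorphic in $x$, also across the real locus. At a non-real point the two copies of $\z$ act by the Hamiltonians at $x$ and at $\bar x$.

\smallskip
(H3) Let $X=\pone$, and let $\GG$ be constant or of Iwahori type at $0$, with level structure of order $N$ at $\infty$. Over a given quasi-compact set of underlying bundles, $\Bun$ is a smooth separated scheme for large $N$. Let $S$ be a closed finite type family of modifications of the trivial torsor at points of $\mathbb A^1$, projective over a base $T$. Then $S$ embeds as a closed subscheme of the product of this scheme with $T$, for large $N$. Indeed, a matrix of rational functions with bounded poles which equals $1$ to high order at $\infty$ is the identity, so the map is a proper monomorphism. Thus every test section on $S$ comes from a smooth family of half-densities. In particular, these actions are jointly faithful.

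\begin{corollary}\label{R}
The algebra $\HH(G)$ is commutative. The subspace $R(G)=\bigoplus_{\la\in\Lambda_G}V_\la$ is a subalgebra on which $\LG$ acts by automorphisms. It is a finitely generated normal domain, and $\HH(G)=\z\otimes R(G)$.
\end{corollary}

\begin{proof}
By (H1) and continuity, operators commute also at coincident points. Commutativity follows by (H3). Multiplication is then $\z$-bilinear and compatible with $\pa$, so Lemma \ref{tann} gives the second assertion.

The product $h_\la h_\mu$ is a highest weight vector and a non-zero positive distribution. Hence it is a positive multiple of $h_{\la+\mu}$. The monoid $\Lambda_G$ is the intersection of a lattice with a rational cone, so $R(G)^{N^\vee}$ is a finitely generated normal domain. It is standard that these three properties pass from $R(G)^{N^\vee}$ to $R(G)$.
\end{proof}

By \eqref{der} and (H1), the operator-valued point $y(x)$ of $\Spec R(G)$ given by $\xi\mapsto\xi(x)$ satisfies
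\begin{equation}\label{flat}
\pa_xy=-a(x)\cdot y.
\end{equation}

\subsection{Two degenerations}\label{degen}

Let $\mathbf{Gr}$ classify $\GG$-torsors on $\pone$ trivialized away from the divisor $q_t=0$, in one of the following cases.
\begin{enumerate}
\item[(I)] $\GG=G$ and $q_t=z^2+t^2$, with $t\in\R$.
\item[(II)] $\GG$ is the Iwahori group scheme of $G_\C$ at $0\in\pone_\C$, and $q_t=z-t$, with $t\in\C$.
\end{enumerate}
These are the fusion family of \cite{BD} and the family of \cite{Ga,Zh}. They are ind-projective over the $t$-line and carry the determinant bundle $\KK$. The group $\mathbb G_m$ acts by scaling $z$ and $t$. The fiber over $0$ is $\Gr$ in case (I) and the affine flag variety $\Fl$ in case (II).

An element $\xi\in\HH(G_1)$ defines a distribution $\xi_t$ on the fiber over $t\ne0$. For this we use the coordinate $z-it$ in case (I), and $\log(z/t)$ in case (II).

\begin{lemma}\label{limit}\hfill
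\begin{enumerate}
\item For each $\xi$ there is $k$ such that $\xi_t(\varphi)=O(|t|^{-k})$ for all test sections $\varphi$ on $\mathbf{Gr}$.
\item Let $\eta_t$ be invariant distributions on the fibers, supported on a fixed closed subscheme of finite type. Suppose that $\eta_t(\varphi)$ converges as $t\to0$ for each $\varphi$. Then the limit is an invariant distribution on the fiber over $0$. The corresponding operators, applied to a smooth half-density, converge in $C^\infty$, and these limits are compatible with products.
\item Let $\la\in\Lambda_G$ in case (I), and let $\la$ be dominant in case (II). If $\varphi\ge0$ is positive at the point $q_0^\la$, then $\liminf_{t\to0}(h_\la)_t(\varphi)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\xi$ is homogeneous. Then $\xi_t$ is a power of $|t|$ times a translate of $\xi_{\pm1}$ under $\mathbb G_m$. All the $\xi_t$ live on one $\mathbb G_m$-stable subscheme, projective over the $t$-line. Embed it equivariantly into the product of a projective space and the line. The $C^m$-norm of the translate of $\varphi$ then grows at most like a power of $|t|^{-1}$ which does not depend on $\varphi$. Since $\xi$ has finite order, (1) follows.

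(2) By the Banach--Steinhaus theorem the $\eta_t$ are equicontinuous along any sequence $t\to0$, and the limit is a distribution. It is killed by $t$ and $\bar t$, so it lives on the special fiber. The group scheme of jets of sections of $\GG$ along $q_t=0$ is smooth. Hence each element of its special fiber extends to a local section, and invariance passes to the limit.

Equicontinuity gives convergence, with all derivatives in the parameters, on smooth families of test sections. It also allows the test section to converge together with $\eta_t$. This proves the last two assertions.

(3) Along the section $q_t^\la$, the spaces $\Lambda/\Lambda\cap\Lambda'$ and $\Lambda'/\Lambda\cap\Lambda'$ have constant dimension, as one sees on root spaces. For all $t$, including $t=0$, they are dual under the residue pairing defined by $dz$ in case (I), and by $dz/z$ in case (II).

A small piece of the orbit of this section is therefore a family of submanifolds, smooth across $t=0$, on which $|\KK|^{1/2}$ is smoothly identified with densities. For $t\ne0$, integration over this piece is a fixed multiple of a part of the positive measure $(h_\la)_t$.
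\end{proof}

\begin{proposition}\label{bmap}
In case (I) the limits $b^*_\pm(\xi)=\lim_{t\to\pm0}\xi_t$ exist for all $\xi\in\HH(G_1)$. They restrict to algebra homomorphisms $R(G_1)\to R(G)$ which are equivariant for the diagonal $\LG\subset\LG\times\LG$.
\end{proposition}

\begin{proof}
Let $M$ be a summand of $\HH(G_1)$ in Proposition \ref{linear}. It has a finite basis $\xi_l$ over $\z\otimes\z$. Choose $k$ as in Lemma \ref{limit}(1) for all the $\xi_l$. By (H3), we may represent a test section by a smooth family $f_t$ of half-densities.

For $\xi=\sum_l\xi_lc_l\in M$ we have
\[
\xi(it)f_t=\sum_l\xi_l(it)\bigl(c_l(it)f_t\bigr).
\]
By (H2), the family $c_l(it)f_t$ is smooth at $t=0$. Hence the {\em same} exponent $k$ works for all $\xi\in M$. Now
\[
\frac d{dt}\,\xi(it)f_t=i\,(\pa_1\xi-\pa_2\xi)(it)f_t+\xi(it)\frac{df_t}{dt},
\]
and $M$ is stable under $\pa_1$ and $\pa_2$. So every derivative of $\xi_t(\varphi)$ is $O(|t|^{-k})$. Integrating repeatedly, we see that $\xi_t(\varphi)$ has one-sided limits.

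By Lemma \ref{limit}(2) and (H3), the maps $b_\pm^*$ are algebra homomorphisms. Translating along the real axis gives $b^*_\pm\circ(\pa_1+\pa_2)=\pa\circ b^*_\pm$. By (H2), they restrict to the multiplication map $\z\otimes\z\to\z$. It remains to apply Lemma \ref{tann} to the induced maps $\z\otimes R(G_1)\to\z\otimes R(G)$.
\end{proof}

\section{The compact case}\label{compact}

\subsection{A solution on the half-plane}

\begin{lemma}\label{triv}
A $G_\C$-bundle on $\pone$ with a real structure which is compact at some real point is trivial.
\end{lemma}

\begin{proof}
The Harder--Narasimhan reduction is canonical, hence real. A compact group has no proper real parabolic subgroup, so the bundle is semistable. On $\pone$, a semistable bundle with semisimple structure group is trivial.
\end{proof}

Let $G$ be compact. Then $R(G)=\C$ and $R(G_1)=\bigoplus_\la V_\la\otimes V_\la^*$. So $b^*_\pm$ are two points $y_\pm$ of $\Spec R(G_1)$ fixed by the diagonal $\LG$.

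\begin{proposition}\label{cpx}
The map $g\mapsto(g,1)y_+$ is an isomorphism $\LG\simeq\Spec R(G_1)$. It identifies $y_-$ with $e^{2\pi i\rho}$, and $h_\la$ with a positive multiple of $\Delta_\la$.
\end{proposition}

\begin{proof}
Take $X=\pone$ with no level structure. The trivial bundle is an open point of $\Bun(\R)$ and carries a positive half-density $f_0$. By Lemma \ref{triv}, its real modifications are trivial. So $f_0$ is an eigenvector of all the operators $\xi(x)$.

The eigenvalue of $v_j(x)$ is holomorphic on $\C$ and homogeneous of negative degree under dilations. Hence it is zero. By \eqref{flat} and Proposition \ref{bmap}, the eigenvalues of $R(G_1)$ are given by the point
\[
(e^{-xp_{-1}},e^{-\bar xp_{-1}})\,y_\pm=(e^{-2i\im(x)p_{-1}},1)\,y_\pm,\qquad\pm\im x>0.
\]
The eigenvalue of $h_\la$ is positive. So the equivariant map $R(G_1)\to\C[\LG]$ is non-zero on every irreducible summand, and it is an isomorphism by the Peter--Weyl theorem.

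The highest weight vector $h_\la$ goes to a multiple of $\Delta_\la$, and the multiple is positive by \eqref{minor}. The point $y_-$ goes to a central element $c$. Positivity for $\im x<0$ gives $\la(c)=(-1)^{2\lr}$ for all $\la$, so $c=e^{2\pi i\rho}$.
\end{proof}

From now on we use this identification and rescale $h_\la\in\HH(G_1)$ so that $h_\la=\Delta_\la$. The identification does not depend on the choice of compact form, because inner automorphisms act trivially on $\HH(G_1)$.

\subsection{Proof of Theorem \ref{eq}}

Let $G$ be arbitrary. The identifications of $(G_1)_\C$ with $G_\C\times G_\C$ given by $G$ and by the compact form differ by $(1,\theta)$. By functoriality in Theorem \ref{BD}, $\theta$ acts on opers through $\theta^\vee$. Lemma \ref{tann} then shows that both identifications give the same subalgebra $R(G_1)$. In the identification given by $G$, the action on $\Spec R(G_1)=\LG$ is
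\begin{equation}\label{twist}
(g_1,g_2)\cdot A=g_1A\,\theta^\vee(g_2)^{-1}.
\end{equation}
Let $A(x)$ be the point $\xi\mapsto\xi(x)$. The two differential equations in \eqref{system} follow from \eqref{der}, (H1) and \eqref{twist}.

Exchanging $x$ and $\bar x$ induces an automorphism of $\Spec R(G_1)$ which exchanges the two factors in \eqref{twist}. It must have the form $A\mapsto c\,\theta^\vee(A)^{-1}$ with $c$ central. It permutes the $h_\la$ up to positive factors. Evaluating at $e^{-itp_{-1}}$ gives $c=e^{2\pi i\rho}$.\qed

\section{General case}\label{general}

By Proposition \ref{bmap} and \eqref{twist}, $b_+^*$ defines a morphism
\[
b:\Spec R(G)\to\LG
\]
which is equivariant for twisted conjugation. We find its image by computing one example.

\subsection{A solution on the strip}

Let $X=\pone$ with coordinate $\zeta$, and consider the double cover $w^2=\zeta$. Let $\GG$ be the group scheme of $G$-valued functions on the cover which satisfy $g(-w)=\theta(g(w))$. Its real form is $G$ over $\zeta>0$ and is compact over $\zeta<0$. We use the coordinate $u=\log\zeta$ and the branch $w=e^{u/2}$ on the strip $0\le\im u\le\pi$.

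The trivial torsor has $H^1(X,\Lie\GG)=0$, so it is an open point of $\Bun(\R)$. Its automorphism group $K(\R)$ is compact, so it carries a positive half-density $f_0$.

Its real modifications away from $0$ and $\infty$ are trivial. Indeed, such a modification pulls back to a trivial bundle on the cover, by Lemma \ref{triv} applied to $w\mapsto-\bar w$. The trivialization which agrees with the given one at the point $\infty$ is unique. Hence it is compatible both with $\theta$ and with the real structure.

Thus $f_0$ is an eigenvector of all the operators $\xi(u)$ on the closed strip.

\begin{lemma}\label{residue}
The oper of $f_0$ is $\pa_u+a_K$.
\end{lemma}

\begin{proof}
Write $\g_\C=\mathfrak k\oplus\mathfrak p$. Let $\g_{\rm out}$ be the Lie algebra of sections of $\Lie\GG_\C$ regular away from $\zeta=1$. The distributions supported at the base point of $\Gr$ form the vacuum module $\mathbb V$. Pairing them with $f_0$ at $\zeta=1$ gives a functional $\ell$ on $\mathbb V$, which we normalize to be $1$ on the vacuum. We have to find $\ell|_\z$.

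\smallskip
{\em Step 1: invariance.} Since $f_0$ comes from $\Bun$, the functional $\ell$ is invariant under a natural lifting of $\g_{\rm out}$ to $\ghat$. By the residue theorem, the linear inclusion $\g(\!(z)\!)\subset\ghat$ gives another lifting. We claim that the two coincide.

They differ by a character of $\g_{\rm out}$. We have $\mathfrak p=[\mathfrak k,\mathfrak p]$ and $\mathfrak k=[\mathfrak k,\mathfrak k]+[\mathfrak p,\mathfrak p]$. Hence every character has the form $J\mapsto\chi_0(J(0))+\chi_\infty(J(\infty))$, where $\chi_0,\chi_\infty$ are characters of $\mathfrak k$. Under both liftings the constants $\mathfrak k$ act trivially on the fiber at the base point, so $\chi_0+\chi_\infty=0$. Both liftings are invariant under $w\mapsto1/w$, so $\chi_0=\chi_\infty$. This proves the claim.

Since $\g(\!(z)\!)=\g_{\rm out}+\g[[z]]$, the invariance determines $\ell$.

\smallskip
{\em Step 2: a twisted module.} Consider the $\theta$-twisted affine algebra at the critical level. Let $M$ be its module induced from the trivial character of the modes $J_n$, $n\ge0$. Denote the generator by $e$ and the dual homogeneous functional by $e^*$. Then $M$ is a $\theta$-twisted module over the vertex algebra $\mathbb V$ \cite{Li}.

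The algebra $\g_{\rm out}$ is spanned by the elements $J\zeta^m(\zeta-1)^{-k}$ with $0\le m\le k$ and $\theta J=e^{2\pi im}J$. Apply such an element to $v$ in $\langle e^*,Y(v,1)e\rangle$. By the twisted Jacobi identity, the result is a sum of terms containing either $J_n$ with $n\le m-k$ on the left, or $J_n$ with $n\ge m$ on the right. All these terms vanish. Therefore
\[
\ell(v)=\langle e^*,Y(v,1)e\rangle.
\]
For $v\in\z$, the degree zero mode of $Y(v,\zeta)$ acts by a scalar on the generator of the twisted Verma module of highest weight $0$. So $\ell(v)$ can be computed in any twisted module with a highest weight vector of weight $0$.

\smallskip
{\em Step 3: free fields.} Choose $\theta$-stable Cartan and Borel subalgebras $\mathfrak h\subset\mathfrak h\oplus\mathfrak n$. We use the Wakimoto embedding of $\mathbb V$ into the tensor product of the $\beta\gamma$-system on $\mathfrak n$ and a commutative algebra generated by an $\mathfrak h^*$-valued field $\mathbf b(\zeta)$. Under this embedding
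\[
h(\zeta)=-\sum_{\alpha>0}\alpha(h):\!\gamma_\alpha\beta_\alpha\!:(\zeta)+\langle\mathbf b(\zeta),h\rangle,\qquad h\in\mathfrak h,
\]
and $\z$ acts through the Miura oper $\pa_\zeta+p_{-1}-\mathbf b(\zeta)$ (\cite{Fr1}, Sects.~6.1 and 8.3). The embedding is $\theta$-equivariant, so twisted Fock modules give twisted $\mathbb V$-modules, as in \cite{Sz}.

Take $\mathbf b(\zeta)=\nu/\zeta$ with $\theta\nu=\nu$, and use an eigenbasis of $\mathfrak n$ for $\theta$ and $\mathfrak h^\theta$. The pairs corresponding to $\mathfrak n\cap\mathfrak p$ have half-integral modes, and
\[
\langle\beta(\zeta')\gamma(\zeta)\rangle=\frac{(\zeta/\zeta')^{1/2}}{\zeta'-\zeta}
=\frac1{\zeta'-\zeta}-\frac1{2\zeta}+O(\zeta'-\zeta).
\]
Hence the Fock vacuum is a highest weight vector of $\mathfrak h^\theta$-weight $\nu+\rho_{\mathfrak p}$. Here $\rho_{\mathfrak p}=\rho-\rho_K$ is the half-sum of the weights of $\mathfrak n\cap\mathfrak p$.

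So we take $\nu=\rho_K-\rho$. In the coordinate $u$, the Miura oper becomes
\[
\pa_u+p_{-1}-\nu-\rho=\pa_u+p_{-1}-\rho_K.
\]
The weights $\rho_K$ and $-\rho_K$ are conjugate under the Weyl group of $K$. Therefore this oper is $\pa_u+a_K$. In particular, the answer is unchanged by the Chevalley involution, which relates the different sign conventions for the Feigin--Frenkel isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{real}}

Let $y_0\in\Spec R(G)$ be the eigenvalue of $f_0$ at $u=0$. Let $A(u)\in\LG$ be its eigenvalue inside the strip. Since $\theta^\vee(a_K)=a_K$, Theorem \ref{eq} and Lemma \ref{residue} give
\[
A(u)=e^{-ua_K}\,b(y_0)\,e^{\bar ua_K}.
\]
The side $\im u=\pi$ carries the compact form and is approached from below. By Proposition \ref{cpx}, $A(u)$ tends to $e^{2\pi i\rho}$ there. Letting $u\to\pi i$, we obtain
\[
b(y_0)=e^{2\pi ia_K}e^{2\pi i\rho}=A_G.
\]
All the numbers $h_\la(y_0)$ are positive. So the ideal of the orbit of $y_0$ contains no highest weight vector, and this orbit is dense. Hence the closure of the image of $b$ is $\ol\OO_G$.

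Let $\la\in\Lambda_G$. The element $b^*\Delta_\la$ is a highest weight vector of weight $2\la$. By Lemma \ref{limit}(3), it is a positive multiple of $h_\la^2$. We rescale $h_\la\in\HH(G)$ so that
\[
h_\la^2=b^*\Delta_\la.
\]
The integral closure of $\C[\ol\OO_G]$ in $R(G)$ is $\LG$-stable and contains all the $h_\la$. So it equals $R(G)$, and $b$ is finite.

The field generated by $\C(\OO_G)$ and the $h_\la$ is stable under $\g^\vee$, because $J(h_\la)=J(h_\la^2)/2h_\la$ for $J\in\g^\vee$. So this field contains $R(G)$. Since $R(G)$ is normal, we conclude that $\Spec R(G)=Y_G$.

Part (1) now follows from the definition of $R(G)$, part (2) from \eqref{flat}, and part (3) from Proposition \ref{bmap}. Part (4) follows from Corollary \ref{R} and (H3).\qed

\section{The case of parabolic points}\label{iwahori}

In this section $G$, $\Gr$ and $\Fl$ are complex. Let $I$ be the Iwahori subgroup, $I_+$ its pro-unipotent radical, $T\subset B$ a maximal torus and a Borel subgroup in $I$, and $\pi:\Fl\to\Gr$ the projection.

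Put $\KK_g=\det(\Ad_g\Lie I:\Lie I)$ and define $\HH_I$ as in Section \ref{dist}, by restriction of scalars. The bundle $\KK$ has a square root $L$ of degree $-1$ on every Schubert line. The residue pairing defined by $dz/z$ gives an invariant section $\omega_w$ of $K_{\Fl_w}\otimes L^{-1}$ on each Schubert cell. It has degree $0$ for loop rotation. We write $|\omega_w|^2$ for the corresponding distribution.

In the standard splitting of $\ghat$, invariance under $I$ means highest weight $-\rho$. The endomorphism algebra of the Verma module $\mathbb M_{-\rho}$ is $\z_I$, acting through the center (\cite{Fr1}, Sect.~9.5). We lift $\z_I$ to a graded subalgebra of the center, and put $Q=\z_I\otimes\z_I$.

\subsection{The boundary value}

Put $\widetilde A(u)=e^{up_{-1}}A(u)e^{-\bar up_{-1}}$ and $x=e^u$, with $\im u$ bounded. Fix a representation of $\LG$. By Lemma \ref{limit}(1) there is $k$ such that the entries of $\widetilde A(u)f_x$ are $O(|x|^{-k})$ for every family $f_x$ which is smooth at $x=0$. We may take $k\in\frac14+\frac12\mathbb Z_{\ge0}$.

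Recall that $v_j(x)/x$ is holomorphic at $0$. By \eqref{system}, the derivatives of $\widetilde A(u)f_x$ in $u$ and $\bar u$ are therefore finite sums of expressions of the same kind, multiplied by $x$ or $\bar x$ and by polynomials in $u,\bar u$. So these derivatives are $O(|x|^{1/2-k})$.

If $k>\frac12$, integration lowers $k$ by $\frac12$. Once $k=\frac14$, it shows that $\widetilde A(u)f_x$ converges, with error $O(|x|^{1/4})$, to a limit independent of $\im u$. By (H3) and Lemma \ref{limit}(2), this limit is an $\HH_I$-valued point $A_0$ of $\LG$. Its entries are central in $\HH_I$, because operators at different points commute.

Since $A(u+2\pi i)=A(u)$, we have $e^{2\pi ip_{-1}}A_0e^{2\pi ip_{-1}}=A_0$. Taking logarithms shows that $A_0$ is a point of $\ZZ$. We obtain a homomorphism
\[
c:Q\otimes\C[\ZZ]\to\HH_I.
\]
Moreover, $A(u)=e^{-(u+\bar u)p_{-1}}A_0+o(1)$. This gives \eqref{asym}, since $H_\la$ transforms as a section of $|K_X|^{-2\lr}$. It remains to prove that $c$ is bijective.

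\subsection{An upper bound for $\HH_I$}

\begin{lemma}\label{cell}
Away from the boundary of $\Fl_w$, the $I_+$-invariant distributions supported on $\Fl_w$ form a free $Q$-module with generator $|\omega_w|^2$.
\end{lemma}

\begin{proof}
Let $\delta_w$ be the $*$-direct image of $K_{\Fl_w}$ to $\Fl$, and let $M_w=\Gamma(\Fl,\delta_w\otimes L^{-1})$. If $w$ has length zero, then $M_w=\mathbb M_{-\rho}$.

Otherwise, write $w=w's$ with $s$ simple and $w'<w$. The residue map $\delta_w\to\delta_{w'}$ is surjective, and its kernel is pulled back along the $\pone$-fibration attached to $s$. After the twist by $L^{-1}$, this kernel has degree $-2+1=-1$ along the fibers, so it has no cohomology. Hence $M_w\simeq M_{w'}$.

By induction, $M_w\simeq\mathbb M_{-\rho}$, and $\omega_w$ is the highest weight vector since it has degree $0$. The central character forces every singular vector of $\mathbb M_{-\rho}$ to have weight $-\rho$. So the $I_+$-invariants of $M_w$ are $\z_I\,\omega_w$. The proof of Lemma \ref{orbit} identifies the distributions in question with the invariants in $M_w\otimes\ol M_w$.
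\end{proof}

\begin{lemma}\label{finite}
The $N$-invariant distributional half-densities on $G/B$, where $N=[B,B]$, have a basis $D_w$ indexed by the Weyl group $W$. For a linear order refining the Bruhat order, $D_w$ is supported on the cells up to $w$ and equals the invariant density on the cell $w$. Only the multiples of $D_1$ transform under $T$ by the character of $D_1$.
\end{lemma}

\begin{proof}
The argument of Lemma \ref{cell} applies to $G/B$. The Verma module of highest weight $-\rho$ for $\g$ is irreducible, so each cell contributes at most its invariant density.

Now twist the half-densities by an unramified character depending on a parameter $\varepsilon$ in a generic direction. The standard intertwining integrals give $|W|$ meromorphic families of $N$-invariant distributions, linearly independent for generic $\varepsilon$. Their meromorphic combinations which are regular at $\varepsilon=0$ specialize to a space of dimension $|W|$. So every cell does contribute.

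By Frobenius reciprocity, the last assertion says that the representation of $G$ on half-densities on $G/B$ has only scalar endomorphisms. This representation is irreducible \cite{Ko}.
\end{proof}

Let $\HH_I^\la\subset\HH_I$ consist of the elements supported over $\ol\Gr_\la$. Let $n_\la$ be the number of $I$-orbits in $\ol\Gr_\la$.

\begin{proposition}\label{upper}
The space $\HH_I^\la$ has a filtration with $n_\la$ steps, whose subquotients embed into $Q$ compatibly with loop rotation.
\end{proposition}

\begin{proof}
Filter by support, using a linear order on the $I$-orbits in $\ol\Gr_\la$ which refines the closure order. Let $C$ be one of these orbits. We work away from the preimages of the preceding ones.

The stabilizer in $I_+$ of the $T$-fixed point of $C$ acts on the fiber of $\pi$ through a maximal unipotent subgroup. So the distributions $D_w$ of Lemma \ref{finite} induce $I_+$-invariant distributions on $\pi^{-1}(C)$, one for each cell. By Lemma \ref{cell} and induction on the support, these form a $Q$-basis of all the $I_+$-invariant distributions supported on $\pi^{-1}(C)$.

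The torus $T$ commutes with $Q$ and fixes the distribution induced by $D_1$. By Lemma \ref{finite}, the $I$-invariant distributions are exactly the $Q$-multiples of this one.
\end{proof}

\subsection{Proof of Theorem \ref{parab}}

Let $E_\la\subset\C[\ZZ]$ be the image of the summand $V_\la\otimes V_\la^*$ of $\C[\LG]$. Forgetting the Borel reduction shows that $c(E_\la)\subset\HH_I^\la$.

\smallskip
{\em Injectivity.} In the degeneration (II), $(h_\la)_x$ equals, up to $o(1)$, a polynomial in $\log|x|$ with coefficients in $c(E_\la)$. These coefficients are supported on the special fiber of the closure of $\ol\Gr_\la\times\mathbb G_m$. This fiber has dimension $2\lr$.

By Lemma \ref{limit}(3), one of the coefficients, say $\eta_\la$, is non-zero near $z^\la$. The cell through $z^\la$ also has dimension $2\lr$, so it is open in the support of $\eta_\la$. This cell lies over $\Gr_\la$. Restricting a linear relation to the cell of a maximal $\la$ and using Lemma \ref{cell}, we see that the $\eta_\la$ are linearly independent over $Q$.

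Thus the $Q$-module spanned by the $c(E_\la)$ with $\lr\le n$ has rank at least a positive constant times $n^r$.

The kernel of $c$ is graded by the components of $\Fl$, that is, by the characters of the center of $\LG$. The variety $\ZZ$ is smooth of dimension $r$, and the center permutes its components transitively. So a non-zero kernel would contain a non-zero-divisor. Over the fraction field of $Q$, the image of $c$ would then have Krull dimension less than $r$. The rank above would be $O(n^{r-1})$, a contradiction.

\smallskip
{\em Surjectivity.} By a theorem of Ginzburg \cite{Gi}, the image of the enveloping algebra of the centralizer of a principal nilpotent in $\operatorname{End}V_\la$ is isomorphic to $H^\bullet(\ol\Gr_\la)$. Hence $\dim E_\la\ge n_\la$.

Real dilations of $z$ act on $A_0$ through $e^{tp_{-1}}$. So they act unipotently on $c(E_\la)$. On $Q$ they act with finite-dimensional eigenspaces $Q_d$. By Proposition \ref{upper}, $\HH_I^\la$ is the sum of its generalized eigenspaces, and the one of degree $d$ has dimension at most $n_\la\dim Q_d$. It contains $c(Q_d\otimes E_\la)$, whose dimension is at least this number.

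Therefore $\HH_I^\la=c(Q\otimes E_\la)$. The spaces $\HH_I^\la$ span $\HH_I$, so $c$ is surjective.\qed

\section{Eigenvalues of the Hecke operators}\label{eigen}

\subsection{Distributions on the stack}

Choose an auxiliary non-real point $s$, and let $W_N\to\Bun$ add a level structure of order $N$ at $s$. Over any quasi-compact open substack, $W_N$ is a smooth separated scheme for large $N$. A distribution on $\Bun(\R)$ is a family of functionals on compactly supported smooth half-densities on these manifolds, invariant under the level groups and compatible with integration along the fibers.

For $x\ne s$, the operators $\xi(x)$ preserve compact supports. They commute with the level groups and with integration along the fibers. So they act on distributions by transposition. Using two auxiliary points at once, one sees that the action does not depend on $s$. Hence it is defined for all $x\notin D$, and the identities proved above hold for it in the weak sense.

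\subsection{Proof of Corollary \ref{reality}}

Let $\mathcal B$ be the algebra generated by all the operators $\xi(x)$, acting on the cyclic module generated by $\psi$. It is a non-zero commutative algebra.

\smallskip
{\em Eigenvectors of the Hamiltonians.} In this case \eqref{system} and \eqref{realeq} are linear differential equations with scalar coefficients. So $A$ and $y$ are determined linearly by their values at one point of each component of their domains. Hence $\mathcal B$ is finitely generated and has a homomorphism to $\C$. Applying it to $A$ and $y$, we obtain the required solution of \eqref{system}, \eqref{realeq} and \eqref{bc}. The assertion about eigenvalues follows, since the homomorphism preserves scalars.

\smallskip
{\em Eigenvectors of the Hecke operators.} Suppose that $H_\la(x)$ acts by a scalar $\Phi_\la(x)$ for all non-real $x$. The image of $\HH(G_1)$ in $\mathcal B$ at a given $x$ is a non-zero algebra of countable dimension. So it has a homomorphism to $\C$.

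This homomorphism expresses the holomorphic Taylor series of $\Phi_\la$ at $x$ as the minor $\Delta_\la$ of a fundamental solution of an oper on the formal disc. The series is non-zero, because the oper Borel reduction is generically opposite to any horizontal one (\cite{Fr2}, Sect.~2). Hence all the $\Phi_\la$ are non-zero on a dense open set.

After inverting the $\Delta_\la$, we have a Gauss decomposition $A=n\,b_-w_0$, with $n\in N^\vee$ and $b_-$ in the opposite Borel subgroup. The gauge transformation by $n^{-1}$ turns $a$ into $p_{-1}$ plus a Cartan-valued term, whose components are logarithmic derivatives of the $\Delta_\la$. So the $v_j$ are differential polynomials in these logarithmic derivatives. Thus the $v_j(x)$ act on $\psi$ by scalars for a dense set of $x$, and by continuity for all $x$. We are back in the previous case.

\smallskip
{\em Square integrable eigenvectors.} Let $\Bun^\circ$ be the dense open substack in the statement, and fix a non-real point $x$. By uniformization \cite{He}, a given real bundle has modifications at $x$ and $\bar x$ which lie in $\Bun^\circ$. The real points of a Schubert variety of $G_1$ are Zariski dense, so it also has real modifications in $\Bun^\circ$.

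By compactness, every test half-density $f$ on $W_N(\R)$, for $N$ large enough, therefore satisfies
\[
|f|\le\sup|f|\cdot\sum_lH_{\la_l}(x)f_l.
\]
Here the sum is finite, and the $f_l\ge0$ are supported over $\Bun^\circ$ and depend only on the support of $f$. The supremum is taken with respect to a fixed positive half-density.

Integrate along the fibers of $W_N\to\Bun$. By Tonelli's theorem and the boundedness of the $H_{\la_l}(x)$, the integral of $|f|$ lies in $L^2$. So every $\psi\in L^2$ defines a distribution on the stack, compatibly with the Hecke operators. The transpose of $H_\la(x)$ on $L^2$ is a multiple of $H_{-w_0\la}(x)$. Hence a joint eigenvector gives an eigendistribution, and the previous case applies.\qed

\begin{thebibliography}{EFK4}

\bibitem[AHV]{AHV} J. Adams, J.-S. Huang, and D. Vogan, {\em Functions on the model orbit in $E_8$}, Represent. Theory {\bf 2} (1998) 224--263.

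\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, {\em Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BK]{BK} A. Braverman and D. Kazhdan, {\em Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. {\bf 184} (2006) 57--84.

\bibitem[Ca]{Ca} G. Carnovale, {\em On spherical twisted conjugacy classes}, arXiv:1104.0216.

\bibitem[DW]{DW} P. Dimakis and R. Wentworth, {\em Discreteness of real $\mathrm{SL}_n$-opers}, arXiv:2610.07453.

\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel, and D. Kazhdan, {\em An analytic version of the Langlands correspondence for complex curves}, Proc. Symp. Pure Math. {\bf 103.2} (2021) 137--202.

\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel, and D. Kazhdan, {\em Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. {\bf 172} (2023) 2015--2071 (arXiv:2103.01509).

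\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel, and D. Kazhdan, {\em Analytic Langlands correspondence for $PGL_2$ on $\pone$ with parabolic structures over local fields}, Geom. Funct. Anal. {\bf 32} (2022) 725--831.

\bibitem[EFK4]{EFK4} P. Etingof, E. Frenkel, and D. Kazhdan, {\em A general framework for the analytic Langlands correspondence}, arXiv:2311.03743.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, {\em Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. {\bf A7}, Suppl. 1A (1992) 197--215.

\bibitem[Fr1]{Fr1} E. Frenkel, {\em Langlands Correspondence for Loop Groups}, Cambridge University Press, 2007.

\bibitem[Fr2]{Fr2} E. Frenkel, {\em Opers on the projective line, flag manifolds and Bethe Ansatz}, Mosc. Math. J. {\bf 4} (2004) 655--705.

\bibitem[GW]{GW} D. Gaiotto and E. Witten, {\em Gauge theory and the analytic form of the geometric Langlands program}, arXiv:2107.01732.

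\bibitem[Ga]{Ga} D. Gaitsgory, {\em Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. {\bf 144} (2001) 253--280.

\bibitem[Gi]{Gi} V. Ginzburg, {\em Variations on themes of Kostant}, Transform. Groups {\bf 13} (2008) 557--573.

\bibitem[He]{He} J. Heinloth, {\em Uniformization of $\mathcal G$-bundles}, Math. Ann. {\bf 347} (2010) 499--528.

\bibitem[Ka]{Ka} M. Kashiwara, {\em The Riemann--Hilbert problem for holonomic systems}, Publ. RIMS {\bf 20} (1984) 319--365.

\bibitem[Ko]{Ko} B. Kostant, {\em On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. {\bf 75} (1969) 627--642.

\bibitem[Li]{Li} H. Li, {\em Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules}, Contemp. Math. {\bf 193} (1996) 203--236.

\bibitem[Lu]{Lu} J.-H. Lu, {\em On a dimension formula for twisted spherical conjugacy classes in semisimple algebraic groups}, arXiv:1001.4001.

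\bibitem[Lus]{Lus} G. Lusztig, {\em Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque {\bf 101--102} (1983) 208--229.

\bibitem[Po]{Po} A. Polishchuk, {\em Compactness of Hecke operators for $\mathrm{PGL}_2$-bundles over local fields}, arXiv:2612.36478.

\bibitem[Ra]{Ra} S. Raskin, {\em A geometric proof of the Feigin--Frenkel theorem}, arXiv:1106.3112.

\bibitem[Sz]{Sz} M. Szczesny, {\em Wakimoto modules for twisted affine Lie algebras}, Math. Res. Lett. {\bf 9} (2002) 433--448.

\bibitem[Zh]{Zh} X. Zhu, {\em On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. {\bf 180} (2014) 1--85.

\end{thebibliography}
\end{document}
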